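# Bounded Resolutions of the Steinberg Module and Integral Cohomology at Infinity for General Linear Groups

Claude

*Autonomous unpublished manuscript*

## Introduction

**(0.1)** Let $\Gamma$ be a subgroup of finite index in $\mathrm{SL}_n(\mathbb Z)$, and let $\bar X$ be the Borel–Serre bordification of the symmetric space of $\mathrm{SL}_n(\mathbb R)$. The virtual cohomological dimension of $\Gamma$ is $\nu=\binom n2$, the dimension of the well-rounded retract $W$ [A]. Ash and McConnell [A-M] showed how to read off from $W$, with any constant coefficients, the restriction from the cohomology of $\bar X/\Gamma$ to that of its boundary. Their method treats one $n$ at a time. We ask what happens as $n$ grows.

The relevant object is the Steinberg module $\mathrm{St}_n=\tilde H_{n-2}(\partial\bar X)$. The group $H_i(\Gamma;\mathrm{St}_n)$ is the equivariant homology of $(\bar X,\partial\bar X)$ in degree $n-1+i$. Away from the primes $\le n+1$ it is also $H^{\nu-i}(W/\Gamma)$. To control it, one wants a resolution of $\mathrm{St}_n$ whose complexity does not grow with $n$.

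Three terms of such a resolution are known. Ash and Rudolph [A-R] found the generators, which are the unimodular symbols. Bykovskii [By] found the relations; see also [C-P]. Brück, Miller, Patzt, Sroka and Wilson [B-M-P-S-W] found the relations among the relations. A possible route to the higher terms was Rognes' connectivity conjecture, proved for fields in [M-P-W], but counterexamples to that conjecture have now been announced [R].

Church, Farb and Putman [C-F-P] conjectured that $H^{\nu-i}(\mathrm{SL}_n(\mathbb Z);\mathbb Q)=0$ for $n>i+1$. Deng [D] has recently proved this with automorphic forms, which do not see torsion. The integral groups $H_i(\mathrm{SL}_n(\mathbb Z);\mathrm{St}_n)$ are known to vanish for large $n$ when $i=0$ [L-S] and $i=1$ [M-N-P]. For $\Gamma_0(p)$, rational vanishing for $i\le2$ and large $n$ is proved in [Ab] and [Ab-M].

**(0.2)** This paper treats every $i$, over the integers.

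We work with the sharbly resolution of $\mathrm{St}_n$, which is spanned in degree $s$ by sets of $n+s$ vectors in $\mathbb Z^n$. Theorem 7.1 says that for each $i$ there are constants $D(i)$ and $r(i)$, **independent of $n$**, with the following property. Through degree $i$, one still has a resolution after discarding every set that has a determinant larger than $D(i)$, and every set that is not the union of a set in a summand of rank $\le r(i)$ with a basis of a complementary summand. So finitely many kinds of generator suffice in each degree, for all $n$ at once.

Theorem 7.4 deduces that
$$H_i(\mathrm{SL}_n(\mathbb Z);\mathrm{St}_n)=0\qquad\text{for every $i$ and all $n\ge n(i)$.}$$
This is the integral form of the stable vanishing predicted in [C-F-P]. It also holds for $\Gamma_0(N)$ and $\Gamma_1(N)$ at every level $N$, and with coefficients in any polynomial functor, in any characteristic. The bound on $n$ is logarithmic in $N$ and linear in the degree of the functor.

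Theorem 7.5 translates this into topology. For these groups and large $n$, restriction of equivariant cohomology to the Borel–Serre boundary is an isomorphism through degree $n-2+i$, with any constant coefficients. Also, $H^{\nu-i}(W/\Gamma;\mathbb F_p)=0$ for *every* prime $p>n+1$. As far as we know, none of these integral statements was previously available for any $i\ge3$.

**(0.3)** The proof is elementary. Ash and Rudolph lower the determinant of a set of $n$ vectors by adjoining a vector $w$ whose coordinates are at most $\frac12$ in absolute value. With more than $n$ vectors this can fail. Take $w=(\frac12,\frac12,\frac12)$ and the lattice $\mathbb Z^3+\mathbb Zw$. All nonzero determinants of $\{e_1,e_2,e_3,e_1-e_2,e_1-e_3\}$ equal $2$, but $\{e_1-e_2,e_1-e_3,w\}$ has determinant $3$.

The remedy is to make $w$ very small in every coordinate where the extra vectors are not very small. Dirichlet's box principle does this for a bounded number of coordinates. If all $n$ coordinates are involved, however, it works only for determinants exponential in $n$.

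We therefore prepare the cycle first, by subdivisions that introduce a vector $v+v'$ and do not raise the largest determinant. Such a subdivision replaces one coordinate by the difference of two. If many coordinates are large, then two are nearly equal, and subdividing makes one of them small. Subdivisions at disjoint pairs commute, so the choices form a highly connected complex and can be made compatibly. At the end only boundedly many coordinates exceed any given threshold, and the box principle applies.

Section 1 recalls the Steinberg module, and Section 2 gives three criteria for acyclicity. Section 3 filters the sharbly complex by determinant and studies one subdivision. Section 4 collects the notation. Section 5 carries out the preparation, and Section 6 lowers the determinant. The main theorems are in Section 7.

**(0.4)** Our constants are explicit but very large, and we do not recover Deng's sharp range $n>i+1$; see (8.1).

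Several ingredients have precedents. Gunnells [G] gave a practical procedure for lowering determinants in degree one. Preparatory subdivisions are familiar from Morelli's work on toric factorization [Mo]. The connectivity argument in (2.3) is a standard one for flag complexes; compare [Me]. The finiteness in (7.2) is of the kind studied by Miller, Nagpal and Patzt [M-N-P]. Proving vanishing by showing that a stabilization map is both surjective and nilpotent is an idea from [C-F-P] and [A-P-S].

## Section 1—Background on the Steinberg Module

**(1.1)** Let $M$ be a free abelian group of rank $n\ge0$, and let $V=M\otimes\mathbb Q$.

**Definition.** A *configuration* is a finite subset $\sigma\subset M-\{0\}$ that spans $V$. Its *degree* is $\#\sigma-n$. A *frame* is a configuration of degree $0$. The *determinant* of a frame $\rho$ is the index in $M$ of the subgroup $\langle\rho\rangle$ it generates.

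Let $\mathrm{Sh}_s(M)$ be generated by symbols $[v_1,\dots,v_{n+s}]$ with $v_j\in M-\{0\}$. The symbol is antisymmetric, and it is zero if two entries coincide or if the entries do not span $V$. Thus $\mathrm{Sh}_s(M)$ is free abelian, with one generator up to sign for each configuration of degree $s$. The boundary $\partial$ is the alternating sum of the deletions. We write $u*[v_1,\dots]=[u,v_1,\dots]$.

Up to a shift, $\mathrm{Sh}(M)$ is the chain complex of the full simplex on $M-\{0\}$ relative to its non-spanning faces. For $n\ge2$, taking spans gives a homotopy equivalence from the complex of non-spanning faces to the Tits building of $V$. By the Solomon–Tits theorem, $\mathrm{Sh}(M)$ is therefore a resolution of the Steinberg module $\mathrm{St}(M)$; compare [L-S], [A-G-M]. The same holds for $n\le1$, with $\mathrm{St}(M)=\mathbb Z$. The group $\mathrm{St}(M)$ is free abelian. Put $\mathrm{St}_n=\mathrm{St}(\mathbb Z^n)$.

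**(1.2) Definition.** A vector $v\in\sigma$ is *split* if some $f\in\mathrm{Hom}(M,\mathbb Z)$ has $f(v)=1$ and vanishes on $\sigma-\{v\}$. A configuration with no split vector is *unsplit*.

A split vector of $\sigma$ belongs to every configuration contained in $\sigma$, and is split there. So the configurations having a split vector span a subcomplex. Let $\mathrm{Sh}^\flat(M)$ be the quotient of $\mathrm{Sh}(M)$ by it.

If $J$ is a set of split vectors of $\sigma$, then $M=\mathbb ZJ\oplus M'$ with $M'=M\cap\operatorname{span}(\sigma-J)$. The set $\sigma-J$ is a configuration in $M'$, and its split vectors are the remaining split vectors of $\sigma$. When $J$ consists of all the split vectors, we call $\sigma-J$ the *core* of $\sigma$, and $\operatorname{rank}M'$ the *rank of the core*.

Filter $\mathrm{Sh}(M)$ by the number of split vectors. Up to the signs of differentials, the associated graded complex is
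$$\bigoplus_{M=\mathbb ZJ\oplus M'}\mathrm{Sh}^\flat(M'),\tag{1.2.1}$$
where $J$ is linearly independent. Degrees are preserved.

**(1.3)** Let $n\ge2$, and let $\Gamma$ have finite index in $\mathrm{SL}_n(\mathbb Z)$. By [B-S], $\bar X$ is contractible and $\partial\bar X$ has the homology of the Tits building, equivariantly. Hence
$$H_j^\Gamma(\bar X,\partial\bar X;\mathbb Z)\cong H_{j-n+1}(\Gamma;\mathrm{St}_n).\tag{1.3.1}$$
Moreover, $\Gamma$ is a virtual duality group of dimension $\nu$ with dualizing module $\mathrm{St}_n$. For every $\Gamma$-module $E$ there is therefore an exact sequence [Br, X.3]
$$H_{\nu-j}(\Gamma;\mathrm{St}_n\otimes E)\to H^j(\Gamma;E)\to\hat H^j(\Gamma;E)\to H_{\nu-j-1}(\Gamma;\mathrm{St}_n\otimes E),\tag{1.3.2}$$
where $\hat H$ is Farrell cohomology. Finite subgroups of $\Gamma$ involve only primes $\le n+1$, so $\hat H^*(\Gamma;E)=0$ if $(n+1)!$ is invertible on $E$.

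**(1.4)** *Example of $\mathrm{GL}_2(\mathbb Z)$.* Expanding $\partial[v,-v,v']$ shows that $[v,v']=[-v,v']$ in $\mathrm{St}_2$. Expanding $\partial[e_1,e_2-\epsilon e_1,e_2]$ then gives
$$[e_1,e_2]=[e_1,e_2-\epsilon e_1]+[e_1-\epsilon e_2,e_2]\qquad(\epsilon=\pm1).\tag{1.4.1}$$
All three bases have determinant $+1$. The same relation holds in $\mathrm{St}_n$ in any two positions of a symbol.

## Section 2—Families of Configurations

From here through Section 6 we fix $i\ge0$. A complex is *$i$-acyclic* if its homology vanishes in degrees $\le i$.

**(2.1) Definition.** A *family* is a set $\mathcal F$ of configurations such that $\sigma\subseteq\sigma'\subseteq\sigma''$ and $\sigma,\sigma''\in\mathcal F$ imply $\sigma'\in\mathcal F$. A subset $\mathcal G\subseteq\mathcal F$ is *closed* if every member of $\mathcal F$ contained in a member of $\mathcal G$ lies in $\mathcal G$.

A family determines a subquotient $C(\mathcal F)$ of $\mathrm{Sh}(M)$. It is spanned by the members of $\mathcal F$, and faces outside $\mathcal F$ are dropped from the boundary. We call $\mathcal F$ acyclic or $i$-acyclic when $C(\mathcal F)$ is. If $\mathcal G$ is closed, then $C(\mathcal G)$ is a subcomplex with quotient $C(\mathcal F-\mathcal G)$. We write $\mathcal F^\flat$ for the family of unsplit members of $\mathcal F$.

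**Lemma.** *Let $\kappa$ map $\mathcal F$ to a well-ordered set, with $\kappa(\sigma')\le\kappa(\sigma)$ for $\sigma'\subseteq\sigma$. If every fiber of $\kappa$ is $i$-acyclic, so is $\mathcal F$.*

*Proof.* In a cycle of degree $\le i$, the terms with the largest value of $\kappa$ form a cycle of the fiber. Subtracting a boundary lowers that value. The process terminates. ∎

**(2.2)** A vector $u$ is an *apex* of $\mathcal F$ if, for every finite set $\sigma$ not containing $u$, we have $\sigma\in\mathcal F$ exactly when $\sigma\cup\{u\}\in\mathcal F$.

**Lemma.** *A family with an apex is acyclic.*

*Proof.* The identity $\partial(u*z)=z-u*\partial z$ holds in $C(\mathcal F)$. ∎

**(2.3)** Put $m=2^{i+2}$. A *pair* is a two-element subset of $M$. A *matching* is a finite set of disjoint pairs.

**Lemma.** *Let $\mathcal P$ be a set of pairs, and for $p\in\mathcal P$ let $\mathcal F_p$ be a closed subset of a family $\mathcal F$. Assume:*

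(a) *for each nonempty matching $\mu\subseteq\mathcal P$, the family $\mathcal F_\mu=\bigcap_{p\in\mu}\mathcal F_p$ is acyclic (possibly empty);*

(b) *each $\sigma\in\mathcal F$ of degree $\le i$ lies in $\mathcal F_\mu$ for some matching $\mu\subseteq\mathcal P$ of size $m$.*

*Then $\mathcal F$ is $i$-acyclic.*

*Proof.* Put $\mathcal F_\varnothing=\mathcal F$. For $\sigma$ of degree $\le i$, let $L(\sigma)$ be the simplicial complex of matchings $\mu$ with $\sigma\in\mathcal F_\mu$.

For each $\mu\in L(\sigma)$ with $0\le\#\mu\le i$, choose inductively a vertex $p(\mu)$ of $L(\sigma)$ disjoint from the members of $\mu$ and from all $p(\mu')$ with $\mu'\subsetneq\mu$. This is possible by (b), since we need avoid at most $2(i+2^i-1)<m$ vectors. The formula $h(\mu)=p(\mu)*(\mu-h\partial\mu)$ contracts the augmented chain complex of $L(\sigma)$ in dimensions $\le i-1$.

Now form the double complex $\bigoplus_\mu C(\mathcal F_\mu)$, with $\mu$ in horizontal degree $\#\mu-1\ge-1$. Its rows are sums of the augmented chain complexes of the $L(\sigma)$. So its total homology vanishes in degrees $\le i-1$. By (a), its total homology in degree $s-1$ is $H_s(C(\mathcal F))$. ∎

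To verify (b) we will use the fact that $Q+2m$ objects placed in $Q$ boxes include $m$ disjoint pairs, each lying in one box.

## Section 3—The Strata. Twins

**(3.1)** Well-order the subgroups of finite index in $M$ so that smaller index comes first. For such a subgroup $\Lambda$, of index $D$, the *stratum* $\mathcal C=\mathcal C(\Lambda)$ is the family of configurations $\sigma$ for which $\Lambda$ is the last of the groups $\langle\rho\rangle$, as $\rho$ runs over the frames in $\sigma$. Every frame in such a $\sigma$ has determinant $\le D$.

For $\sigma\in\mathcal C$ write
$$\alpha=\sigma\cap\Lambda,\qquad\beta=\sigma-\Lambda.$$
Then $\alpha$ spans $V$, so $\#\beta\le\deg\sigma$. Every frame in $\alpha$ is a basis of $\Lambda$; we call it a *basis in $\alpha$*. A subset $\sigma'\subseteq\sigma$ lies in $\mathcal C$ exactly when $\sigma'\cap\Lambda$ spans $V$.

For a basis $\tau$ in $\alpha$, let $\{f_v\}_{v\in\tau}$ be the dual functionals on $V$. They are integral on $\Lambda$, and Cramer's rule gives $|f_v(y)|\le1$ for all $y\in\sigma$.

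Normalize $\det$ by a basis of $M$. If $\pi$ is an ordered set of $n-1$ vectors, Cramer's rule also gives
$$\det(v',\pi)\,v-\det(v,\pi)\,v'+\sum_{y\in\pi}\pm\det(v,v',\pi-\{y\})\,y=0.\tag{3.1.1}$$

**(3.2) Definition.** Linearly independent vectors $v,v'\in\alpha$ are *twins in $\sigma$* if there is a linear functional $g$ on $V$ with
$$g(v)=1,\qquad g(v')=-1,\qquad g=0\text{ on }\alpha-\{v,v'\},\qquad\sum_{x\in\beta}|g(x)|<1.$$

**Lemma.** *If $v,v'$ are twins in $\sigma\in\mathcal C$ and $u=v+v'$, then $\sigma\cup\{u\}\in\mathcal C$.*

*Proof.* Let $\pi\cup\{u\}$ be a frame with $\pi\subseteq\sigma-\{u\}$. If $v\in\pi$, this frame generates the same group as the frame $\pi\cup\{v'\}\subseteq\sigma$. The case $v'\in\pi$ is symmetric. If neither lies in $\pi$, apply $g$ to (3.1.1):
$$|\det(u,\pi)|=|\det(v,\pi)+\det(v',\pi)|\le D\sum_{y\in\pi}|g(y)|<D.\qquad∎$$

**(3.3)** A finite set $\gamma$ of vectors is *cyclic* if each member is in the span of the others. Equivalently, $\gamma$ satisfies a linear relation with all coefficients nonzero. The empty set is cyclic. Put $\operatorname{null}\gamma=\#\gamma-\dim\operatorname{span}\gamma$.

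A *coloop* of a finite set is a member not in the span of the others. Removing the coloops leaves the largest cyclic subset and preserves the nullity. A coloop $v$ of $\alpha$ lies in every basis in $\alpha$. Its dual functional $f_v$ vanishes on $\alpha-\{v\}$, and so does not depend on the basis.

Let $b=i+(2i+2)^i+2m$. The *excess* of a cyclic set is $\operatorname{ex}\gamma=\#\gamma-b\operatorname{null}\gamma$.

**Lemma.** *Let $v,v'$ be twins in $\sigma$, and let $u=v+v'$. If $\gamma\subseteq\alpha\cup\{u\}$ is cyclic and contains $u$, there is a cyclic $\gamma'\subseteq\alpha-\{u\}$ with $\operatorname{ex}\gamma'>\operatorname{ex}\gamma$.*

*Proof.* On $\alpha\cup\{u\}$ the functional $g$ is nonzero only at $v$ and $v'$. So $\gamma$ contains both or neither. Take a relation on $\gamma$ with all coefficients nonzero, and substitute $v+v'$ for $u$.

If $\gamma$ contains neither, the new relation shows that $\gamma'=(\gamma-\{u\})\cup\{v,v'\}$ is cyclic. Its size and the dimension of its span are both larger by one, so $\operatorname{ex}\gamma'=\operatorname{ex}\gamma+1$.

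If $\gamma$ contains both, let $\gamma'$ be the largest cyclic subset of $\gamma-\{u\}$. Its nullity is $\operatorname{null}\gamma-1$, and the new relation shows that it contains $\gamma-\{u,v,v'\}$. So $\operatorname{ex}\gamma'\ge\operatorname{ex}\gamma+b-3>\operatorname{ex}\gamma$. ∎

## Section 4—Summary of Notation

In Sections 5 and 6 we fix $\Lambda$, its index $D$, and representatives $w_1,\dots,w_D$ for $M/\Lambda$. The letters $\alpha,\beta$ always refer to the configuration $\sigma$ under discussion. For a functional $f$ on $V$ that is integral on $\Lambda$, put
$$\|f\|_\beta=\max\Big(\{|f(x)|:x\in\beta\}\cup\{t^{-1}\operatorname{dist}(f(w_t),\mathbb Z):1\le t\le D\}\Big).$$

Besides $m$ and $b$, we use the following numbers, defined for integers $k>i$:
$$Q(k)=(2k)^ik^k,\qquad B(k)=Q(k)+bi+2m.$$
*None of these depends on $n$ or $D$.*

Suppose $\#\beta\le i$. The functionals $f$ as above with $|f|\le1$ on $\beta$ can be sorted into $Q(k)$ boxes so that $\|f-f'\|_\beta\le1/k$ within each box. To do this, sort the values $f(x)$ for $x\in\beta$, and the fractional parts of $f(w_t)$ for $t\le k$, into intervals of length $1/k$. The terms with $t>k$ are automatically small.

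A basis $\tau$ of $\Lambda$ is *$\beta$-sparse* if, for every $k>i$, at most $B(k)$ of its dual functionals satisfy $\|f_v\|_\beta>1/k$. Define
$$\begin{aligned}\mathcal C_1&=\{\sigma\in\mathcal C:\text{every cyclic subset of $\alpha$ has excess}\le0\},\\ \mathcal C_2&=\{\sigma\in\mathcal C_1:\text{every basis in $\alpha$ is $\beta$-sparse}\}.\end{aligned}$$
Both are closed in $\mathcal C$, since shrinking $\beta$ cannot increase $\|f\|_\beta$. If $\sigma\in\mathcal C_1$ has degree $\le i$, then all but at most $bi$ members of $\alpha$ are coloops.

## Section 5—Reduction to Sparse Configurations

**(5.1) Proposition.** *The family $\mathcal C^\flat-\mathcal C_1^\flat$ is $i$-acyclic.*

*Proof.* Well-order the cyclic subsets of $\Lambda$ of positive excess so that smaller excess comes first. Send $\sigma$ to the last such subset of $\alpha$. By Lemma 2.1 it suffices to treat the fiber $\mathcal F$ over one set $\gamma$.

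For each pair $p\subseteq\gamma$, let $\mathcal F_p$ consist of the $\sigma\in\mathcal F$ in which the members of $p$ are twins. This is closed in $\mathcal F$. We verify the hypotheses of Lemma 2.3.

(a) Suppose $\mathcal F_\mu$ is nonempty, and let $\{v,v'\}\in\mu$. We claim that $u=v+v'$ is an apex. Let $\sigma$ be a set not containing $u$.

Suppose $\sigma\in\mathcal F_\mu$. Then $\sigma\cup\{u\}\in\mathcal C$ by Lemma 3.2, and its last cyclic set is still $\gamma$ by Lemma 3.3. The functional $g$ of every pair in $\mu$ vanishes on $u$, so these pairs remain twins. The vector $u$ is not split, and any other split vector would already be split in $\sigma$. Thus $\sigma\cup\{u\}\in\mathcal F_\mu$.

Conversely, suppose $\sigma\cup\{u\}\in\mathcal F_\mu$. Since $\gamma$ has maximal excess, Lemma 3.3 shows that $u\notin\gamma$. So $\sigma$ contains $\gamma$, and in particular $v$ and $v'$. Hence $\sigma\in\mathcal C$, its last cyclic set is $\gamma$, and the pairs of $\mu$ are twins in it. A split vector of $\sigma$ would lie outside the cyclic set $\gamma$. Its functional would then vanish on $u$, making it split in $\sigma\cup\{u\}$. Thus $\sigma\in\mathcal F_\mu$.

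(b) Let $\sigma\in\mathcal F$ have degree $\le i$, and choose a basis $\tau$ in $\alpha$. Since $\#\gamma>b$, the set $\gamma\cap\tau$ has more than $(2i+2)^i+2m$ members. Sort these members $v$ by the values $f_v(y)\in[-1,1]$ for $y\in\sigma-\tau$, using intervals of length $1/(i+1)$. We obtain $m$ disjoint pairs $\{v,v'\}$ for which $g=f_v-f_{v'}$ satisfies
$$\sum_{y\in\sigma-\tau}|g(y)|\le\frac i{i+1}<1.$$
As $g$ is integral on $\Lambda$, it vanishes on $\alpha-\tau$. So these pairs are twins. ∎

**(5.2) Proposition.** *The family $\mathcal C_1^\flat-\mathcal C_2^\flat$ is $i$-acyclic.*

*Proof.* Apply Lemma 2.1 to $\sigma\mapsto\beta$, using a well-order in which smaller sets come first. This lets us fix $\beta$. We may assume $\#\beta\le i$, since otherwise there is nothing in degrees $\le i$.

For a basis $\tau$ of $\Lambda$ put $\psi(\tau)=\sum_{v\in\tau}\|f_v\|_\beta$. On the bases that occur, $\psi$ takes finitely many values, because $f_v(M)\subseteq D^{-1}\mathbb Z$ and $|f_v|\le1$ on $\beta$. Well-order the non-sparse ones so that smaller $\psi$ comes first. Send $\sigma$ to the last non-sparse basis in $\alpha$. By Lemma 2.1 again, it suffices to treat the fiber $\mathcal F$ over one basis $\tau$. From now on the $f_v$ are dual to $\tau$.

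Choose $k>i$ such that more than $B(k)$ of the $f_v$ have norm $>1/k$. Let $\mathcal P$ consist of the pairs $\{v,v'\}\subseteq\tau$ with
$$\|f_v-f_{v'}\|_\beta\le1/k<\min(\|f_v\|_\beta,\|f_{v'}\|_\beta).\tag{5.2.1}$$
For such a pair $p$, let $\mathcal F_p$ consist of the $\sigma\in\mathcal F$ for which $f_v$ and $f_{v'}$ vanish on $\alpha-\{v,v',v+v'\}$. This is closed in $\mathcal F$. In its members $v,v'$ are twins, with $g=f_v-f_{v'}$, because $i/k<1$. We verify the hypotheses of Lemma 2.3.

(a) Let $\{v,v'\}\in\mu$ and $u=v+v'$. We claim again that $u$ is an apex of $\mathcal F_\mu$. Let $\sigma$ be a set not containing $u$.

Suppose $\sigma\in\mathcal F_\mu$. By Lemmas 3.2 and 3.3, $\sigma\cup\{u\}$ lies in $\mathcal C_1$. It is unsplit, it has the same $\beta$, and it satisfies the vanishing conditions for all pairs in $\mu$. We must check that $\tau$ is still its last non-sparse basis.

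The vectors $v,v'$ are coloops of $\alpha$. A new basis $\tau''$ contains $u$. It cannot contain both $v$ and $v'$, and it contains one of them because $g\ne0$. Say it contains $v$. Replacing $u$ by $v'$ gives a basis $\tau'$ in $\alpha$. The dual basis of $\tau''$ is obtained from that of $\tau'$ by replacing $f_v$ with $f_v-f_{v'}$, which has smaller norm by (5.2.1). So if $\tau''$ is not sparse, neither is $\tau'$, and
$$\psi(\tau'')<\psi(\tau')\le\psi(\tau).$$
Thus $\sigma\cup\{u\}\in\mathcal F_\mu$.

Conversely, suppose $\sigma\cup\{u\}\in\mathcal F_\mu$. As $u\notin\tau$, we have $\tau\subseteq\sigma$, and the only point to check is that $\sigma$ is unsplit. A split vector $y$ of $\sigma$ would lie in $\tau$, with splitting functional $f_y$. Then $\|f_y\|_\beta=0$, so $y\ne v,v'$ and $f_y(u)=0$. This would make $y$ split in $\sigma\cup\{u\}$. Thus $\sigma\in\mathcal F_\mu$.

(b) Let $\sigma\in\mathcal F$ have degree $\le i$. More than $B(k)-bi=Q(k)+2m$ members $v$ of $\tau$ are coloops of $\alpha$ with $\|f_v\|_\beta>1/k$. The boxes of Section 4 give $m$ disjoint pairs $p\in\mathcal P$ among them, and $\sigma\in\mathcal F_p$ for each. ∎

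**(5.3) Corollary.** *The map $H_s(C(\mathcal C_2^\flat))\to H_s(C(\mathcal C^\flat))$ is surjective for $s\le i$.*

## Section 6—Lowering the Determinant

**(6.1)** Starting from $T_{-1}=1$, define for $0\le s\le i$
$$k_s=2(i+1)^2T_{s-1},\qquad a_s=bi+B(k_s),\qquad T_s=\big(3(i+1)a_s\big)^{a_s}+1.$$
These numbers increase with $s$ and do not depend on $n$ or $D$. In (6.1) and (6.2) we assume $D\ge T_i$.

To each $\sigma\in\mathcal C_2$ of degree $s\le i$ we attach a vector $w(\sigma)$. Choose a basis $\tau$ in $\alpha$. Call $v\in\tau$ *quiet* if it is a coloop of $\alpha$ and $\|f_v\|_\beta\le1/k_s$. At most $a_s$ members of $\tau$ are not quiet.

By the box principle, there are distinct $t,t'\le T_s$ such that $f_v(w_t-w_{t'})$ is within $1/(3(i+1)a_s)$ of an integer for every $v$ that is not quiet. Reducing $w_t-w_{t'}$ modulo $\Lambda$, we get $w(\sigma)\in M-\Lambda$ with
$$|f_v(w(\sigma))|\le\begin{cases}1/2&\text{for all }v\in\tau,\\ 1/(3(i+1)a_s)&\text{if $v$ is not quiet.}\end{cases}\tag{6.1.1}$$
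Put
$$\sigma^+=\sigma\cup\{w(\sigma'):\sigma'\subsetneq\sigma,\ \sigma'\in\mathcal C\}.$$
Note that $\sigma^+\cap\Lambda=\alpha$.

**Lemma.** *If $\rho\in\mathcal C$ has degree $\le i$ and $\rho\subseteq\sigma^+$, then $\rho\cup\{w(\sigma)\}\in\mathcal C$.*

*Proof.* We first show that
$$|f_v(y)|\le(i+1)^{-2}\qquad\text{for quiet $v$ and }y\in\sigma^+-\Lambda.\tag{6.1.2}$$
This is clear for $y\in\beta$. Let $y=w(\sigma')$. Since $v$ is a coloop of $\alpha$, it belongs to the basis chosen for $\sigma'$, with the same dual functional. So $|f_v(y)|\le\frac12$. Also $y\equiv w_t-w_{t'}\pmod\Lambda$ for some $t,t'\le T_{s-1}$. Hence
$$|f_v(y)|=\operatorname{dist}(f_v(w_t-w_{t'}),\mathbb Z)\le2T_{s-1}\|f_v\|_\beta\le(i+1)^{-2}.$$

Now let $\pi\subseteq\rho$ have $n-1$ members, and put $\delta(y)=\det(y,\pi)/D$. It suffices to prove $|\delta(w(\sigma))|<1$. The functional $\delta$ has absolute value $\le1$ on $\rho$, and it is nonzero on at most $i+1$ members of $\rho$. Write
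$$\delta(w(\sigma))=\sum_{v\in\tau}f_v(w(\sigma))\,\delta(v).$$

The set $\rho$ contains a basis in $\alpha$, and each $v\in\tau$ has coordinates in $[-1,1]$ with respect to it. Hence $|\delta(v)|\le i+1$. By (6.1.1), the vectors that are not quiet contribute at most $\frac13$ in absolute value.

The quiet vectors are coloops of $\alpha$, so they lie in $\rho$. Those in $\pi$ contribute nothing. If at most one lies outside $\pi$, the quiet vectors contribute at most $\frac12$.

Otherwise, let $v'$ be any quiet vector outside $\pi$, and let $v$ be another. Apply $f_v$ to (3.1.1). Every determinant there is formed from members of $\rho$, and $f_v$ vanishes on $\pi\cap\Lambda$. Since $\#(\rho-\Lambda)\le i$, (6.1.2) gives
$$|\delta(v')|\le\sum_{y\in\pi-\Lambda}|f_v(y)|\le\frac{i}{(i+1)^2}.$$
There are at most $i+1$ such $v'$, so again the quiet vectors contribute at most $\frac12$. In all cases $|\delta(w(\sigma))|\le\frac56$. ∎

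**(6.2) Proposition.** *If $D\ge T_i$, the map in Corollary 5.3 is zero for $s\le i$.*

*Proof.* Define $h:C(\mathcal C_2)\to C(\mathcal C)$ on degrees $\le i$, inductively, by
$$h(\sigma)=w(\sigma)*(\sigma-h\partial\sigma).$$
By induction, $z=\sigma-h\partial\sigma$ is a cycle of $C(\mathcal C)$ whose terms $\rho$ are subsets of $\sigma^+$. By Lemma 6.1, adjoining $w(\sigma)$ to these terms keeps them in $\mathcal C$. Since $w(\sigma)\notin\Lambda$, a face of $\rho$ lies in $\mathcal C$ exactly when its union with $w(\sigma)$ does. So $\partial(w(\sigma)*z)=z$ in $C(\mathcal C)$. That is, $\partial h+h\partial$ is the inclusion in degrees $\le i$.

It remains to see that $h$ descends to the unsplit quotients. Let $v$ be split in $\sigma$, with functional $f$. For every $\sigma'\subseteq\sigma$ in $\mathcal C$, the basis chosen for $\sigma'$ contains $v$, and its dual functional there is $f$. By (6.1.1), $f(w(\sigma'))$ is an integer of absolute value $\le\frac12$, so it is zero. Therefore $v$ is split in every term of $h(\sigma)$. ∎

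**(6.3) Corollary.** *The family $\mathcal C(\Lambda)^\flat$ is $i$-acyclic if $D\ge T_i$. It is $i$-acyclic for every $\Lambda$ if $n>bi+B(T_i^2)$.*

*Proof.* The first statement follows from (5.3) and (6.2).

Suppose $D<T_i$, and let $\sigma\in\mathcal C_2^\flat$ have degree $\le i$. Let $v$ be a coloop of $\alpha$. If $\|f_v\|_\beta=0$, then $f_v$ vanishes on $\beta$ and is integral on $M$, so $v$ is split. As $\sigma$ is unsplit, we get $\|f_v\|_\beta\ge D^{-2}>T_i^{-2}$. By sparseness, $\alpha$ has at most $B(T_i^2)$ coloops, and so $n\le bi+B(T_i^2)$. For larger $n$, the complex $C(\mathcal C_2^\flat)$ is thus zero in degrees $\le i$, and (5.3) finishes the proof. ∎

## Section 7—The Main Results

**(7.1) Theorem.** *For every $i\ge0$ there are integers $r(i)$ and $D(i)$ such that the following hold for every $M$.*

(i) *If $\operatorname{rank}M>r(i)$, then $\mathrm{Sh}^\flat(M)$ is $i$-acyclic.*

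(ii) *Let $Y\subseteq\mathrm{Sh}(M)$ be the subcomplex spanned by the configurations whose core has rank $\le r(i)$ and whose frames all have determinant $\le D(i)$. Then $\mathrm{Sh}(M)/Y$ is $i$-acyclic. In particular,*
$$Y_i\to Y_{i-1}\to\cdots\to Y_0\to\mathrm{St}(M)\to0$$
*is an exact sequence of $\mathrm{GL}(M)$-modules. The number of $\mathrm{GL}(M)$-orbits of configurations in each $Y_s$ is bounded independently of $M$.*

*Proof.* Take $D(i)=T_i$ and $r(i)=bi+B(T_i^2)$. Part (i) follows from Corollary 6.3, by applying Lemma 2.1 to the map that sends a configuration to its stratum. In the same way, in every rank, the quotient of $\mathrm{Sh}^\flat$ by the configurations with all determinants $\le D(i)$ is $i$-acyclic.

A configuration has the same determinants as its core. So by (1.2.1), $\mathrm{Sh}(M)/Y$ has a finite filtration whose graded pieces are sums of complexes of these two kinds. Hence it is $i$-acyclic.

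Finally, the orbit of a configuration is determined by the isomorphism type of its core in the lattice $M'$. In rank $\le r(i)$ there are finitely many orbits of frames of determinant $\le D(i)$. Given the frame, Cramer's rule leaves finitely many choices for each further vector. ∎

From now on we take $r(i)$ nondecreasing in $i$, as we may.

**(7.2)** Let $K_p(M)$ be the direct sum of the groups $\mathrm{St}(M')$ over all tuples $(v_1,\dots,v_p;M')$ of nonzero vectors and a subgroup with $M=\mathbb Zv_1\oplus\dots\oplus\mathbb Zv_p\oplus M'$. Thus $K_0(M)=\mathrm{St}(M)$. Define
$$\mathbf d\big((v_1,\dots,v_p)\otimes x\big)=\sum_j(v_1,\dots,\hat v_j,\dots,v_p)\otimes(v_j*x),$$
where $v_j*x\in\mathrm{St}(\mathbb Zv_j\oplus M')$. Antisymmetry of symbols gives $\mathbf d^2=0$.

**Theorem.** *If $\operatorname{rank}M>r(i)+i$, then $K(M)$ is $i$-acyclic.*

*Proof.* Replace each $\mathrm{St}(M')$ by its resolution $\mathrm{Sh}(M')$. The operators $\mathbf d$ and $\partial$ anticommute, and the total complex has the homology of $K(M)$. By (1.2), a generator of it is a configuration $\sigma$ in $M$ together with a word in distinct split vectors of $\sigma$.

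Filter by the number of split vectors of $\sigma$. Up to signs, the graded complex is
$$\bigoplus_{M=\mathbb ZJ\oplus M'}\mathrm{Inj}(J)\otimes\mathrm{Sh}^\flat(M').$$
Here $\mathrm{Inj}(J)$ is the augmented complex of injective words on $J$, with words of length $p$ in degree $p$. By Farmer's theorem [F], its homology is concentrated in degree $\#J$. In each summand either $\#J>i$ or $\operatorname{rank}M'>r(i)$. So one factor is $i$-acyclic. Both are complexes of free abelian groups in nonnegative degrees, so the product is $i$-acyclic too. ∎

**(7.3)** Fix a level $N\ge1$, and put $\ell=\lfloor\log_2N\rfloor+2$. For $a\in(\mathbb Z/N)^\ell$, let $\xi(a)$ be the class of $[e_1,\dots,e_\ell]\otimes a$ in the coinvariants of $\mathrm{SL}_\ell(\mathbb Z)$ on $\mathrm{St}_\ell\otimes\mathbb Z[(\mathbb Z/N)^\ell]$.

**Lemma.** *$\xi(a)=0$ for every $a$.*

*Proof.* In any two positions, (1.4.1) gives
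$$\xi(c,c',\dots)=\xi(c+\epsilon c',c',\dots)+\xi(c,c'+\epsilon c,\dots).\tag{7.3.1}$$
If $c=c'=0$ this reads $\xi=2\xi$. So $\xi(a)=0$ when $a$ has two zero coordinates.

Choose any $\ell-1$ positions. Since $2^{\ell-1}>N$, two subsets of them have the same sum. This gives a nonempty relation $\sum\pm a_j=0$ among those positions. If it has at least two terms, apply (7.3.1) to two of them, with the matching sign $\epsilon$. Each of the two resulting vectors satisfies a shorter nonempty relation. So we may assume that one of the chosen coordinates is zero, without altering the remaining coordinate. Repeating this with the $\ell-1$ positions other than that zero produces a second zero. ∎

**(7.4)** Let $\Gamma_1(N)$ and $\Gamma_0(N)$ be the stabilizers in $\mathrm{SL}_n(\mathbb Z)$ of $e_1\bmod N$ and of the subgroup it generates.

Let $F$ be a functor from finitely generated free abelian groups to abelian groups that is polynomial of degree $\le d$, meaning that its cross effects of order $d+1$ vanish. Examples are a constant abelian group ($d=0$), or a Schur functor of degree $d$ tensored with $\mathbb F_p$. The functors $F(-\oplus\mathbb Z^c)$ also have degree $\le d$. The cross effects give a decomposition, natural in $L$,
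$$F(L\oplus\mathbb Z^c)=\bigoplus_{J\subseteq\{1,\dots,c\},\ \#J\le d}F_J(L),\qquad F_J(L)\subseteq F(L\oplus\mathbb Z^J).\tag{7.4.1}$$
Put
$$n(i,N,d)=r(i)+(i+1)(i+d+\ell+1).$$

**Theorem.** *Let $\Gamma\subseteq\mathrm{GL}_n(\mathbb Z)$ contain $\Gamma_1(N)$ as a normal subgroup, and let $F$ have degree $\le d$. If $n\ge n(i,N,d)$, then*
$$H_q(\Gamma;\mathrm{St}_n\otimes F(\mathbb Z^n))=0\qquad\text{for all }q\le i.$$
*This applies to $\Gamma_0(N)$ and, with $N=1$, to $\mathrm{SL}_n(\mathbb Z)$ and $\mathrm{GL}_n(\mathbb Z)$.*

*Proof.* Write $G_n=\mathrm{SL}_n(\mathbb Z)$ and $n_i=n(i,N,d)$. Call a $G_n$-module *standard* if it is a direct sum of modules $F(\mathbb Z^n)\otimes\mathbb Z[(\mathbb Z/N)^n]$ with $F$ of degree $\le d$. Its restriction to $G_{n'}$ is standard for $n'<n$. By Shapiro's lemma and the Hochschild–Serre spectral sequence, it suffices to prove that $H_i(G_n;\mathrm{St}_n\otimes E)=0$ for standard $E$ and $n\ge n_i$. We use induction on $i$, and put $c=d+\ell$.

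Let $n-c<n'\le n$. Then $n'\ge r(i)+i+2$, and $n'-(i+1)\ge n_{i-1}$ if $i\ge1$. For $p<n'$, the group $G_{n'}$ is transitive on the tuples defining $K_p(\mathbb Z^{n'})$, with stabilizer $G_{n'-p}$. By Theorem 7.2, $K(\mathbb Z^{n'})\otimes E$ is $i$-acyclic. So there is a spectral sequence with
$$\mathsf E^1_{p,q}=H_q(G_{n'-p};\mathrm{St}_{n'-p}\otimes E)\qquad(p<n')$$
that converges to zero in total degrees $\le i$. By induction, $\mathsf E^1_{p,q}=0$ for $q<i$ and $p\le i+1$. Hence $\mathsf E^1_{1,i}\to\mathsf E^1_{0,i}$ is surjective. This map is induced by $x\mapsto e_{n'}*x$.

Composing $c$ such maps, we find that
$$H_i(G_{n-c};\mathrm{St}_{n-c}\otimes E)\to H_i(G_n;\mathrm{St}_n\otimes E)\tag{7.4.2}$$
is surjective. It is induced by adjoining the last $c$ basis vectors to each symbol. We now show that it is zero.

We may assume $E=F(\mathbb Z^n)\otimes\mathbb Z[(\mathbb Z/N)^n]$. By (7.4.1), its restriction to $G_{n-c}$ is the sum of the modules
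$$F_J(\mathbb Z^{n-c})\otimes\mathbb Z[(\mathbb Z/N)^{n-c}]\otimes a,\qquad\#J\le d,\quad a\in(\mathbb Z/N)^c.$$
Fix one summand. Among the last $c$ coordinates, choose a set $I$ of size $\ell$ disjoint from $J$. The group $\mathrm{SL}(\mathbb Z^I)\subseteq G_n$ centralizes $G_{n-c}$ and fixes $F_J(\mathbb Z^{n-c})$ pointwise.

On this summand, the map inserts in the coordinates $I$ the element $[e_j:j\in I]\otimes a|_I$ of $\mathrm{St}(\mathbb Z^I)\otimes\mathbb Z[(\mathbb Z/N)^I]$. Inserting any other element of that module also gives a map on homology, depending linearly on the element. Conjugation acts trivially on the homology of $G_n$, so the map depends only on the class of the element in the $\mathrm{SL}(\mathbb Z^I)$-coinvariants. Our class is zero by Lemma 7.3. Thus (7.4.2) is both surjective and zero. ∎

**(7.5) Theorem.** *Let $\Gamma_1(N)\subseteq\Gamma\subseteq\Gamma_0(N)$, let $n\ge n(i,N,0)$, and let $A$ be any abelian group.*

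(i) *The restriction map $H^j_\Gamma(\bar X;A)\to H^j_\Gamma(\partial\bar X;A)$ is an isomorphism for $j\le n-2+i$, and is injective for $j=n-1+i$.*

(ii) *The map $H^j(\Gamma;A)\to\hat H^j(\Gamma;A)$ is an isomorphism for $j\ge\nu-i$.*

(iii) *If $(n+1)!$ is invertible on $A$, then $H^j(W/\Gamma;A)=H^j(\Gamma;A)=0$ for $j\ge\nu-i$.*

*Proof.* By Theorem 7.4 and (1.3.1), the integral equivariant homology of $(\bar X,\partial\bar X)$ vanishes through degree $n-1+i$. By universal coefficients, so does its cohomology with values in $A$. This gives (i). Parts (ii) and (iii) follow from (1.3.2) and Theorem 7.4 for the constant functor $A$. ∎

For $n\ge n(i,N,d)$, the same proof gives the statements about group cohomology in (ii) and (iii) with coefficients $F(\mathbb Z^n)$.

## Section 8—Practical Comments and Related Results

**(8.1)** The recursion in (6.1) bounds $D(i)$ and $r(i)$ by a tower of exponentials of height linear in $i$. Nothing suggests that this is the true order of growth. A lower limit comes from [B-C-G-P], where $H_{n-1}(\mathrm{SL}_n(\mathbb Z);\mathrm{St}_n)$ is shown to have exponentially growing rank. We do not know whether integral vanishing holds in a linear range.

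**(8.2)** Theorem 7.1 involves no level or weight. For any subgroup $\Gamma\subseteq\mathrm{GL}_n(\mathbb Z)$ and any $\Gamma$-module $E$, the hyperhomology group $H_s(\Gamma;Y\otimes E)$ maps onto $H_s(\Gamma;\mathrm{St}_n\otimes E)$ for $s\le i$, and isomorphically for $s<i$. In particular, the image of a class under a Hecke operator can always be rewritten using determinants bounded independently of $n$, the level and the operator. This is the kind of rewriting sought in [A-R] and [G], although our constants are far too large for computation.

**(8.3)** The $E^1$ page of Quillen's rank spectral sequence for the $K$-theory of $\mathbb Z$ consists of the groups $H_i(\mathrm{GL}_n(\mathbb Z);\mathrm{St}_n)$. By Theorem 7.4, each row $i$ of the integral spectral sequence has only finitely many nonzero entries.

**(8.4)** The Euclidean property of $\mathbb Z$ enters through the bound $\frac12$ in (6.1.1). The box arguments use compactness of the set of real numbers of absolute value $\le1$. We have not treated other number rings, where one or both of these inputs may fail.
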